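\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\ok}{\overline k}
\newcommand{\oF}{\overline{\mathbb F}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
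\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fP}{\mathfrak P}
\newcommand{\one}{\mathbf 1}
\newcommand{\perf}{^{\mathrm{perf}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{tr.deg}

\title{Differential algebraic relations among Goss's zeta values on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Green and Ngo Dac found the algebraic relations among Goss's zeta values at positive integers on an elliptic curve. Such a value has hyperderivatives, and it is the value at $z=1$ of an entire function of $z$. We prove that the Taylor coefficients of the partial zeta functions at all nonzero separable algebraic points, for all positive exponents prime to the characteristic, are algebraically independent together with all their hyperderivatives. The Euler--Carlitz values are the only exceptions. The theorem holds for all curves and all places at infinity simultaneously. We prove a corresponding theorem for the values of Artin $L$-functions at all nonzero algebraic points.
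\end{abstract}

\subjclass[2020]{Primary 11J93; Secondary 11G09, 11M38, 12H10}
\keywords{Goss's zeta values, hyperderivatives, algebraic independence, Mahler's method}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Background}
The odd values of Riemann's zeta function are expected to be algebraically independent. For the Carlitz zeta values of $\F_q[\theta]$ the corresponding statement is a theorem of Chang and Yu \cite{CY}. It was extended to varying constant fields in \cite{CPY}, and Lutes and Papanikolas \cite{LP} treated $L$-values at $1$ for rings of class number one. Green and Ngo Dac \cite{GND} then settled the case of the coordinate ring of an elliptic curve. They proved that the period and Anderson's zeta values $\zeta_\rho(b_i,n)$ are algebraically independent, where $b_i$ runs through a basis of the Hilbert class field and $n$ is divisible neither by the characteristic $p$ nor by $q-1$. They deduced the same for Goss's zeta values. More recently, the transcendence of $L$-values of Drinfeld modules and of Artin representations over $\F_q(\theta)$ was proved in \cite{GeN,Ye}.

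Two features of positive characteristic make it natural to ask for more. First, a zeta value is itself a Laurent series, so one can ask for the relations among its hyperderivatives. This question has been answered for the Carlitz period \cite{Mau2}, for periods and logarithms of Drinfeld modules \cite{Nam}, and for periods of certain Anderson modules \cite{MN}. The closest work on zeta values is that of Harada and Matsuzuki \cite{HM}, who treat hyperderivatives of Anderson--Thakur series for the polynomial ring. Second, the integer $n$ is only one point on a whole line of Goss's plane, and the zeta function is entire along this line. One can therefore ask about its values and derivatives at the other algebraic points of the line. We answer both questions together, for arbitrary curves.

\subsection{Statement of Results}
Let $k=\F_p(\theta)$ and $k_\infty=\F_p((1/\theta))$, and let $\Ci$ be the completion of an algebraic closure of $k_\infty$. Inside $\Ci$, let $\ok$ be the algebraic closure of $k$, and let $F$ and $F_\infty$ be the separable closures of $k$ and $k_\infty$. The hyperderivatives $\partial^l(\theta^i)=\binom il\theta^{i-l}$ of $k_\infty$ extend uniquely to $F_\infty$. A family $(x_i)$ in $F_\infty$ is \emph{differentially independent} over a subfield if the family $(\partial^lx_i)_{i,\,l\ge0}$ is algebraically independent over it.

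A \emph{base field} is a global field $K\subset F$ over which $F$ is separable. Let $\F_q$ be its constant field and $\infty$ the place induced by $\Ci$, with degree $d_\infty$, normalized valuation $v_\infty$ and completion $K_\infty$. Let $A$ be the ring of elements of $K$ regular away from $\infty$. Every curve with a closed point arises in this way: take for $\theta$ a separating function with no other pole. Distinct base fields may be isomorphic or nested, or may have finite intersection.

For each $K$ we fix a sign function $\sgn$ and Goss's homomorphism $I\mapsto[I]\in\ok^\times$ on fractional ideals, so that $[bA]=b/\sgn(b)$. We also fix a nonzero period $\pi_K$ of a sign-normalized rank one Drinfeld $A$-module. We put
\[ \cP=F(\partial^l\pi_K:\ l\ge0,\ K\text{ a base field}). \]

\subsection{Partial zeta functions}
Let $\fa$ run through representatives of the ideal classes of $A$. For $n\ge1$ and $\nu\in\Z/(q^{d_\infty}-1)$ with $\nu\equiv n\pmod{q-1}$, the series
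\[ \zeta(\fa,\nu,n;z)=\sum_{j\in\Z}z^j\sum_{b\in\fa,\ v_\infty(b)=-j}\frac{\sgn(b)^\nu}{b^n} \]
converges on $\Ci^\times$. Let $\zeta^{(i)}(\fa,\nu,n;z)$ be its $i$th Taylor coefficient at the point $z$. The Euler--Carlitz and Frobenius relations read
\[ \zeta(\fa,0,n;1)\in F\pi_K^n,\qquad \zeta(\fa,p\nu,pn;z^p)=\zeta(\fa,\nu,n;z)^p. \]

\begin{theoremx}[Section \ref{sec:partial}]\label{thm:A}
Let $K$ run through all base fields, $\fa$ and $\nu$ as above, $n$ through the positive integers prime to $p$, and $i$ through the nonnegative integers. Then the numbers
\[ \zeta^{(i)}(\fa,\nu,n;z),\qquad z\in F^\times,\quad(\nu,i,z)\ne(0,0,1), \]
are differentially independent over $\cP$. If $z$ runs through all of $\ok^\times$, they are algebraically independent over $\cP$.
\end{theoremx}

Together with the transcendence of $\pi_K$, the case of one elliptic curve, $z=1$, $i=0$ and no hyperderivatives is the main theorem of \cite{GND}. The case $A=\F_q[\theta]$, $z=1$, $i=0$ is close in substance to \cite{HM}. Theorem \ref{thm:remainder} accounts for hyperderivatives at inseparable points as well.

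\subsection{Artin $L$-functions and periods}
Let $V$ be a continuous representation of $G_K=\Gal(F/K)$ on a finite dimensional $\oF$-vector space. Using arithmetic Frobenius elements and coinvariants under inertia, set
\[ L(V,n;z)=\prod_{P\subset A}\det\bigl(1-z^{\deg P}[P]^{-n}\mathrm{Frob}_P\mid V_{I_P}\bigr)^{-1}. \]
This power series in $z$ is entire (Proposition \ref{prop:trace}). Multiplying $z$ by a root of unity amounts to twisting $V$. We therefore fix a subgroup $\mathcal Z$ with $\ok^\times=\oF^\times\times\mathcal Z$ and take $z\in\mathcal Z$. Call $(V,n,z)$ \emph{critical} if $z=1$ and each $\gamma\in\Gal(F_\infty/K_\infty)$ acts on $V$ as the scalar $\gamma(\pi_K^n)/\pi_K^n$. For $x$ algebraic over $k_\infty$, let $x^\sharp$ be the first of $x,x^p,x^{p^2},\dots$ that lies in $F_\infty$.

\begin{theoremx}[Section \ref{sec:Goss}]\label{thm:B}
Let $K$ run through all base fields, $V$ through the isomorphism classes of irreducible representations of $G_K$, $n$ through the positive integers prime to $p$, and $z$ through $\mathcal Z$. The critical values $L(V,n;1)$ lie in $\ok^\times\pi_K^{n\dim V}$. The remaining numbers $L(V,n;z)^\sharp$ are differentially independent over $\cP$.
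\end{theoremx}

For completeness we also describe $\cP$ (see Remark \ref{rem:periods}). Let $\one_K$ be the indicator function of $G_K$ on the group $\Aut(F)$ of all field automorphisms of $F$. Monomial relations of the kind below are familiar from the period symbols of \cite{BCPW}.

\begin{theoremx}[Section \ref{sec:periodrel}]\label{thm:C}
Let $K$ run through a finite set of base fields.

1) If $\sum n_K\one_K=0$ with $n_K\in\Z$, then $\prod\pi_K^{n_K}\in\ok$.

2) If the $\one_K$ are linearly independent modulo $p$, for instance if there is only one $K$, then the $\pi_K$ are differentially independent over $F$.
\end{theoremx}

Here is the plan of the proof, with the origin of its ingredients.
\begin{itemize}
\item In Section \ref{sec:periods} we interpolate periods by Mahler functions. This idea is due to Denis \cite{Den}. It was developed by Adam--Denis and by Estienne (see \cite{Est}, where a parameter like our $z$ appears). Hyperderivatives act on the coefficients of these functions, which corresponds to the prolongations of \cite{Mau1,NP}.
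\item In Section \ref{sec:logs} we prove that linearly independent logarithms are differentially independent. The separation of weights follows Chang--Yu \cite{CY} and Hardouin \cite{Har}, as in \cite{GND}. Nakayama's lemma then handles all orders of differentiation at once.
\item In Sections \ref{sec:modules}--\ref{sec:det} we express $L$-values as determinants of logarithms. This is a class formula in the line of \cite{Laf,Tae,CGL}, reduced to minimal size in the spirit of \cite{AT,ANT,GM}. We need it over Artinian algebras and beyond the disc where the Euler product converges, so we prove it directly.
\item In Section \ref{sec:main} a Jacobian computation carries the independence from the logarithms to their determinants. Sections \ref{sec:partial} and \ref{sec:Goss} specialize the result.
\end{itemize}

\section{Background}

\subsection{Notation}
The Taylor map $\cD(y)=\sum_l\partial^l(y)\epsilon^l$ is a ring homomorphism, and $\frac d{d\epsilon}\cD(y)=\cD(\partial y)$ with $\partial=\partial^1$. The operator $\partial^l$ preserves $F$ and is continuous on finite separable extensions of $k_\infty$. It commutes with multiplication by $\kappa$th powers when $\kappa>l$ is a power of $p$. The kernel of $\partial$ on $F$ is $F^p$, and the finite extensions of $F$ are the fields $F(\theta^{1/p^e})$.

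An \emph{auxiliary field} is a base field $E$ whose infinite place has degree one over its constant field $\F_Q$. Choose a uniformizer $\alpha\in E$ at that place, put $u=1\otimes\alpha$, and set
\[ \cE_E=\Frac(F\otimes_{\F_Q}E)\ \subset\ \Omega_E=F\widehat\otimes_{\F_Q}E_\infty=F((u)). \]
Let $\varphi$ be the $F$-linear substitution $u\mapsto u^Q$, and let $\partial^l$ act on $\Omega_E$ coefficientwise. These operators commute and preserve $\cE_E$. For a large power $\kappa$ of $Q$, we write $\ev(y)$ for the value of a convergent series $y$ at $u=\alpha^\kappa$. Thus $\ev(c\otimes e)=ce^\kappa$.

When $E$ is enlarged, $\cE_E$ and $\Omega_E$ grow, $\varphi$ is replaced by a power, and $\partial^l$ and $\ev$ are unchanged. We write $\cE$ and $\Omega$ for the unions over all $E$. The auxiliary fields that are Galois over a given base field are cofinal.

\begin{lemma}\label{lem:sep}
Let $c_i\in\ok$ be linearly independent over $F$ and let $y_i\in\Omega_E$. If $\sum c_iy_i$ lies in the perfect closure $\cE_E\perf$, then all $y_i$ lie in $\cE_E$.
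\end{lemma}

\begin{proof}
The field $\cE_E$ is separable algebraic over $\F_p(\theta,u)$, and both $\partial$ and $d/du$ extend to $\Omega_E$. So $\Omega_E/\cE_E$ is separable, that is, linearly disjoint from $\cE_E\perf$. The $c_i$ stay independent over $\cE_E$, and the lemma follows.
\end{proof}

\subsection{Drinfeld--Hayes modules}
We recall facts from \cite{Hay} and \cite[Chapter 7]{Gos}. Let $K$ be a base field and $H^+$ its narrow Hilbert class field. The extension $H^+\oF/K$ is abelian and unramified outside $\infty$. Let $\sigma_I$ be the Artin symbol of a fractional ideal $I$. It is trivial on $H^+$ exactly when $I=bA$ with $\sgn(b)=1$.

Let $\rho$ be a rank one Drinfeld $A$-module such that $\rho_b$ has leading coefficient $\sgn(b)$. Its coefficients are integral over $A$ and generate $H^+$. For $I\subset A$, let $\rho_I$ be the monic generator of the left ideal generated by the $\rho_b$, $b\in I$. It has integral coefficients, and
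\begin{equation}\label{eq:Hayes}
\rho_I\rho_b=\sigma_I(\rho_b)\rho_I,\qquad \rho_{IJ}=\sigma_I(\rho_J)\rho_I,\qquad \rho_{bA}=\sgn(b)^{-1}\rho_b.
\end{equation}
For a prime $P$ we have $\rho_P\equiv\tau^{\deg P}$ modulo every prime above $P$.

Let $G_\infty=\Gal(F_\infty/K_\infty)\subset G_K$. The extension $K_\infty(\pi_K)/K_\infty$ is totally ramified, and $\chi(\gamma)=\gamma(\pi_K)/\pi_K$ identifies its Galois group with $\F_{q^{d_\infty}}^\times$. If $\gamma\in G_\infty$ and $\sgn(b)=\chi(\gamma)^{-1}$, then $\gamma=\sigma_{bA}$ on $H^+$, since both multiply the period lattice of $\rho$ by $\chi(\gamma)$.

\subsection{Fernandes's work}
Our only input from transcendence theory is the following analogue of Nishioka's theorem.

\begin{theorem}[Fernandes \cite{Fer}; see also {\cite[Theorem 1.2]{Est}}]\label{thm:Fer}
Let $k'/k$ be finite and $Q\ge2$. Let $h=(h_1,\dots,h_s)^\top\in k'[[u]]^s$ converge near $0$ and satisfy $h(u^Q)=B(u)h(u)$ with $B\in\GL_s(k'(u))$. Let $\beta\in\ok$ with $0<|\beta|<1$ be such that $B(\beta^{Q^j})$ is defined and invertible for all $j\ge0$. Then $\trdeg_kk(h(\beta))=\trdeg_{k(u)}k(u,h)$.
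\end{theorem}

\begin{proposition}\label{prop:transfer}
Let $h\in\Omega_E^s$ satisfy $\varphi(h)=Bh$ with $B\in\GL_s(\cE_E)$, and let $N\ge1$. For all large $\kappa$ we have $\ev(\partial^lh)=\partial^l\ev(h)$ for $l<N$, and
\[ \trdeg_FF(\partial^l\ev(h):l<N)=\trdeg_{\cE_E}\cE_E(\partial^lh:l<N). \]
\end{proposition}

\begin{proof}
Applying $\cD$ shows that $\tilde h=(\partial^lh)_{l<N}$ satisfies a system $\varphi(\tilde h)=\tilde B\tilde h$ of the same kind. Subtracting a long truncation from $\tilde h$ leaves a tail $h''=\tilde B^{-1}\varphi(h'')+b$, where $b$ has entries in $\cE_E$ and vanishes to high order. Hence $h''=\sum_i(\tilde B^{-1}\varphi)^ib$. This series has coefficients in a finite extension of $k$ and converges uniformly on a small disc. The first claim follows by continuity of $\partial^l$, once $\kappa\ge N$.

Let $(e_i)$ be a basis of the separable extension $E/\F_Q(\alpha)$ containing $1$. Then $(e_i^Q)$ is also a basis. So the products $(1\otimes e_i)\tilde h$ satisfy a system with an invertible matrix over $F(u)$. Multiply them by a power of $u$ and apply Theorem \ref{thm:Fer} at $\beta=\alpha^\kappa$. Its hypothesis holds for large $\kappa$ because the system has finitely many singular points.
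\end{proof}

\subsection{Difference Galois groups}
The next lemma is standard (compare \cite[Chapter 1]{PS}). We include the proof because of the positive characteristic.

\begin{lemma}\label{lem:Galois}
Let $\Omega'\supset\Omega_E$ be a field to which $\varphi$ extends with fixed field $F$. Let $\Psi\in\GL_s(\Omega')$ satisfy $\varphi(\Psi)\Psi^{-1}\in\GL_s(\cE_E)$, and put $R=\cE_E\perf[\Psi,\det\Psi^{-1}]$. Let $G$ be the group of $\cE_E\perf$-automorphisms of $R$ commuting with $\varphi$. Then $\xi\mapsto\Psi^{-1}\xi(\Psi)$ identifies $G$ with a Zariski closed subgroup of $\GL_s(\ok)$, and $R^G=\cE_E\perf$.
\end{lemma}

\begin{proof}
The ring $R\otimes R$, formed over the perfect field $\cE_E\perf$, is reduced. The matrix $(\Psi^{-1}\otimes1)(1\otimes\Psi)$ is fixed by $\varphi$. Let $C$ be the $\ok$-algebra generated by its entries and the inverse of its determinant. The map $R\otimes_{\ok}C\to R\otimes R$ is onto. It is also injective. Otherwise some $\ok$-independent elements of $C$ would be dependent over $\Frac R$. Normalize a shortest relation to have a coefficient $1$ and apply $\varphi-1$. Then all coefficients are fixed by $\varphi$, so they lie in $\ok$, a contradiction.

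Thus the $\ok$-points of $C$ correspond to the $\varphi$-equivariant $\cE_E\perf$-endomorphisms of $R$. They form a closed submonoid of $\GL_s(\ok)$, hence a group. If $y\in R^G$, then $y\otimes1-1\otimes y$ vanishes at all points of the reduced algebra $C$. So it is zero, and $y\in\cE_E\perf$.
\end{proof}

We also use that a closed subgroup of $\ok^s$ is the common zero set of additive polynomials. Indeed, the quotient by it is again a vector group.

\section{Constructing Mahler functions connected to periods}\label{sec:periods}

\subsection{The shtuka function}
Fix a base field $K$ and an auxiliary field $E\supset H^+$ with $\pi_K\in E_\infty$. Write $Q=q^m$, and let $O_E$ be the integral closure of $A$ in $E$. Unadorned tensor products are over $\F_q$.

Let $\cQ$ be the total ring of fractions of $F\otimes E$, let $\widehat\cQ=F\widehat\otimes E_\infty$, and let $\phi(c\otimes e)=c\otimes e^q$. Both rings are products of $m$ fields, cut out by idempotents $e_i=\phi^i(e_0)$ for $i\in\Z/m$, with $e_0\cQ=\cE_E$ and $e_0\widehat\cQ=\Omega_E$. We call $e_0y$ the \emph{main component} of $y$. On main components, $\phi^m=\varphi$.

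Make $O_E\{\tau\}$ an $A\otimes O_E$-module by $(b\otimes e)\cdot\mu=e\mu\rho_b$. Fix a separating element $t\in A$. By division by $\rho_t$, this module is free of rank $\deg t$ over $\F_q[t]\otimes O_E$. So it is torsion-free of rank one over $A\otimes O_E$, and we can write
\[ \tau=f\cdot1,\qquad \rho_I=u_I\cdot1\qquad\text{with } f,u_I\in\Frac(K\otimes H^+)^\times. \]
Then $\tau^i=f_i\cdot1$, where $f_i=f\phi(f)\cdots\phi^{i-1}(f)$. In this coordinate $O_E\{\tau\}$ generates an invertible fractional ideal $\fv$ of $F\otimes O_E$. Let $\fj$ denote the ideal generated by the elements $b\otimes1-1\otimes b$, $b\in A$. Since $O_E\{\tau\}/O_E\{\tau\}\tau=(A\otimes O_E)/\fj$, we have
\begin{equation}\label{eq:div}
f\,\phi(\fv)=\fj\,\fv .
\end{equation}

\subsection{Period calculations}
Let $(b_i)$ be a basis of $A$ over $\F_q[t]$ and $(b_i^*)$ its dual basis for the trace form. Following the use of Anderson generating functions in \cite{GND}, put
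\[ \omega=\sum_i\sum_{l\ge0}b_i^*t^l\otimes\exp_\rho\bigl(b_i\pi_K/t^{l+1}\bigr)\in\widehat\cQ. \]
Let $\omega_K$ and $a_K$ be the main components of $\omega$ and $f_m$.

\begin{lemma}\label{lem:omega}
1) The element $\omega$ is a unit and $\phi(\omega)=f\omega$. Hence $\varphi(\omega_K)=a_K\omega_K$.

2) For $\gamma\in G_\infty$, acting on the second factor, $\gamma(\omega)=(1\otimes\chi(\gamma))\omega$.

3) For large $\kappa$ we have $\ev(\omega_K)\in F^\times\pi_K$.
\end{lemma}

\begin{proof}
The map $\lambda\mapsto\sum_lt^l\otimes\exp_\rho(\lambda/t^{l+1})$ is $\F_q[t]$-linear on the period lattice. For $b\in A$ we have $\sum b_i^*\otimes bb_i=\sum bb_i^*\otimes b_i$ in $K\otimes_{\F_q[t]}A$. Hence $\rho_b(\omega)=(b\otimes1)\omega$, where $\tau$ acts as $\phi$. So $\mu\mapsto\mu(\omega)$ is $A\otimes O_E$-linear, which gives $\phi(\omega)=f\omega$. The $b_i^*t^l$ are independent over $\F_q$, so $\omega\ne0$. As $\phi$ permutes the components transitively, $\omega$ is a unit.

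Part 2 holds because $\exp_\rho(K\pi_K)\subset\pi_KK_\infty$, by the product expansion of $\exp_\rho$.

For Part 3, regard the first tensor factor as a variable on the curve of $K$ over $\Ci$. Let $\Xi$ be the point given by $K\subset\Ci$. If $\exp_\rho=\sum c_l\tau^l$, then
\[ \omega=\sum_{i,l}\frac{b_i^*\otimes c_l(b_i\pi_K)^{q^l}}{1\otimes t^{q^l}-t\otimes1} \]
is meromorphic away from $\infty$. The value of $(1\otimes t-t\otimes1)\omega$ at $\Xi$ is $\sum b_i^*b_i\pi_K=\pi_K$. For large $\kappa=q^j$, the defining series of $\phi^j(\omega)$ converges at $\Xi$ to $\ev(\omega_K)$, by rearranging a double series whose terms tend to $0$. Since $\phi^j(\omega)=f_j\omega$ and $f_j$ is rational over $H^+$, we get $\ev(\omega_K)\in F\pi_K$. Finally, a nonzero convergent series has no zeros in a small punctured disc.
\end{proof}

\subsection{Divisors and polar parts}
Now let $K$ run through a finite set, with $E$ as above for all $K$. The closed points of the Dedekind domain $F\otimes_{\F_Q}E$ correspond to the $\F_Q$-embeddings $\iota:E\to\ok$, and $\varphi$ induces $\iota\mapsto\iota^Q$. For each $\iota$ there is a unique $c\in\Z$ such that $\iota(E)^{p^c}$ is a base field, and then $\iota^{p^c}$ extends to some $\sigma\in\Aut(F)$. Hence all $\varphi$-orbits are infinite. Each contains exactly one point of the form
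\[ \iota_\sigma=(\sigma|_E)^{1/p^c},\qquad\text{where } 1\le p^c<Q\text{ and }\sigma\text{ is the $p^c$th power map on }\F_Q. \]
For any separating $b\in E$, the element $\varpi=\sigma(b)\otimes1-1\otimes b^{p^c}$ is a uniformizer at $\iota_\sigma$, and $\partial\varpi=\partial(\sigma b)\in F^\times$.

For $0\le i<m$, the ideal $\phi^i(\fj)$ vanishes exactly at the $\iota_\sigma$ with $\sigma\in G_K$ and $p^c=q^i$, and it vanishes there to order one. So \eqref{eq:div} gives, for some divisor $V_K$,
\begin{equation}\label{eq:diva}
\operatorname{div}(a_K)=\sum_{\iota_\sigma}\one_K(\sigma)\,(\iota_\sigma)+(\varphi^*-1)V_K .
\end{equation}

\begin{lemma}\label{lem:poles}
Put $\delta_j(y)=\partial^{j-1}(\partial y/y)$ for $j\ge1$.

1) If $\prod\omega_K^{n_K}\in\cE_E$, then $\sum n_K\one_K=0$.

2) Suppose that a finite sum $\sum c_{K,j,l}\,\delta_j(\omega_K)^{p^l}$, with $p\nmid j$, $l\ge0$ and $c_{K,j,l}\in F$, lies in $\cE_E$. Then $\sum_Kc_{K,j,l}\one_K=0$ for all $j,l$.
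\end{lemma}

\begin{proof}
Consider the group of divisors and the group $\bigoplus_\iota\cE_E/\mathcal O_\iota$ of polar parts. In both, $\varphi^*$ maps the summand at $\iota^Q$ injectively to the summand at $\iota$. If $D\neq0$ is supported on one orbit, then $(\varphi^*-1)D$ is nonzero at two or more points of it, as one sees at the two ends of the support. So an element of the image of $\varphi^*-1$ that is supported on the points $\iota_\sigma$ is zero. With \eqref{eq:diva}, this proves Part 1.

The homomorphisms $y\mapsto c\,\delta_j(y)^{p^l}$ commute with $\varphi$ and send $\mathcal O_\iota^\times$ into $\mathcal O_\iota$. So they induce maps from divisors to polar parts. Apply $\varphi-1$ to the sum in Part 2. By \eqref{eq:diva} and the preceding paragraph, $\sum c_{K,j,l}\one_K(\sigma)\delta_j(\varpi)^{p^l}$ is regular at $\iota_\sigma$ for every $\sigma$. The leading term of $\delta_j(\varpi)$ is $\pm(\partial\varpi/\varpi)^j$. The pole orders $jp^l$ are pairwise distinct, and Part 2 follows.
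\end{proof}

\subsection{Relations among periods}\label{sec:periodrel}

\begin{proof}[Proof of Theorem \ref{thm:C}]
1) Put $y=\prod\omega_K^{n_K}$, and work on the projective curve of $E$ over $\ok$. By \eqref{eq:diva}, the divisor of $\varphi(y)/y$ is $(\varphi^*-1)V$ plus a divisor defined over $\oF$. Changing $V$ at the infinite place, we may assume $\deg V=0$. Since $\varphi^*-1$ is an isogeny of the Jacobian and points over $\oF$ are torsion, $eV=\operatorname{div}(h)$ for some $e\ge1$ and some function $h$.

Scale $h$ so that $y'=y^e/h$ has leading coefficient $1$. The function $\varphi(y')/y'$ has leading coefficient $1$ and a divisor defined over $\oF$, so it is defined over a finite field. By recursion, the coefficients of $y'$ lie in a finite field too. Hence $\varphi^i(y')=y'^{Q^i}$ for some $i\geq1$, and a power of $y$ is a rational function. Now use Lemma \ref{lem:omega}(3).

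2) Let $S=\ok[\epsilon]/(\epsilon^N)$. Apply Lemma \ref{lem:Galois} to the block diagonal matrix of the multiplications by $\cD\omega_K$ on $\Omega_E[\epsilon]/(\epsilon^N)$. We obtain a closed subgroup $G\subset\prod_KS^\times$. It is the product of its semisimple part $G_s\subset\prod\ok^\times$ and its unipotent part $G_u\subset\mathbb U=\prod(1+\epsilon S)$. By Lemma \ref{lem:poles}(1), no nontrivial monomial in the $\omega_K$ is invariant. So $G_s=\prod\ok^\times$.

For $c\in S^\times$ write $\frac\epsilon c\frac{dc}{d\epsilon}=\sum w_j(c)\epsilon^j$. The element $(c_K)\in G$ adds $w_j(c_K)$ to $\delta_j(\omega_K)$. The $w_j(c_K)$ with $p\nmid j<N$ define a homomorphism from $\mathbb U$ to a vector group. Its kernel is $\mathbb U^p$, as one sees from the first term of $c_K$ whose exponent is prime to $p$. By Lemmas \ref{lem:Galois}, \ref{lem:sep} and \ref{lem:poles}(2), no nonzero additive polynomial vanishes on the image of $G_u$. Hence $G_u\mathbb U^p=\mathbb U$. Iterating gives $G_u=\mathbb U$.

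So $G=\prod S^\times$. A polynomial relation among the $\partial^l\omega_K$, $l<N$, would vanish on a Zariski dense orbit, and is therefore trivial. We conclude by Proposition \ref{prop:transfer} and Lemma \ref{lem:omega}(3).
\end{proof}

\begin{remark}\label{rem:periods}
Theorem \ref{thm:C} covers all relations in $\cP$. Take a finite set of base fields closed under composita. Discard each $K$ for which $G_K$ is a union of strictly smaller groups of the set. By inclusion--exclusion and Part 1, the discarded periods are monomials in the others, up to $\ok^\times$. For each remaining $K$, choose an element of $G_K$ lying in no smaller group. The remaining indicator functions take a unitriangular matrix of values at these elements, so Part 2 applies to them.
\end{remark}

\section{Constructing Mahler functions connected to logarithms}

\subsection{Differential independence of logarithms}\label{sec:logs}
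A \emph{weight} is a triple $\lambda=(K,n,z)$ with $n\ge1$ and $z\in\mathcal Z$. We always take $E$ so large that $z^m\in F$, where $Q=q^m$.

\begin{definition}
A \emph{logarithm of weight $\lambda$} is an element $y\in\Omega$ such that $y-z^ma_K^{-n}\varphi(y)\in\cE_E$ for all large $E$. It is \emph{trivial} if $y\in\cE+F\omega_K^n$.
\end{definition}

By Lemma \ref{lem:poles}(1), $\omega_K^n\notin\cE$. So for $z\ne1$ a trivial logarithm lies in $\cE$.

\begin{theorem}\label{thm:logs}
Let $\lambda=(K,n,z)$ run through finitely many weights with $p\nmid n$. For each, let $y_\lambda=(y_{\lambda,1},\dots,y_{\lambda,s_\lambda})$ be logarithms of weight $\lambda$ that are $F$-linearly independent modulo trivial ones. Fix $N\ge2$ and a finite set $\mathcal K$ of base fields containing those that occur. Then for all large $\kappa$ the numbers $\partial^l\ev(y_{\lambda,i})$, $l<N$, are algebraically independent over
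\[ \cP_N=F(\partial^l\pi_K:\ l<N,\ K\in\mathcal K). \]
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:transfer} to the family $(\omega_K)$ and to the family $(1,\omega_K,y_{\lambda,i})$. By Lemma \ref{lem:omega}(3), it is enough to show that the $\partial^ly_{\lambda,i}$ are algebraically independent over $\cE_E(\partial^l\omega_K:l<N,\,K\in\mathcal K)$.

\emph{The group.} Enlarge the constant field of $E$ so that each $c_\lambda=z^m$ lies in $F^{p^N}$. Then $\cD c_\lambda\equiv c_\lambda\bmod\epsilon^N$. The $c_\lambda$ generate a free abelian group $\Gamma\subset\mathcal Z$. Let $F(\Gamma)$ be the fraction field of its group algebra, with basis $(\mathbf e_c)_{c\in\Gamma}$. Extend $\varphi$ to $\Omega'=F(\Gamma)((u))$ by $\varphi(\mathbf e_c)=c^{-1}\mathbf e_c$. A fixed element of $\Omega'$ is constant in $u$. It is then a rational function on a torus, invariant under a translation that generates a dense subgroup, so it lies in $F$.

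Put $\omega_\lambda=\mathbf e_{c_\lambda}\omega_K^n$ and $\cD\omega_\lambda=\mathbf e_{c_\lambda}\cD\omega_K^n$. Apply Lemma \ref{lem:Galois} to the matrix with diagonal blocks
\[ \cD\omega_K\qquad\text{and}\qquad\begin{pmatrix}\cD\omega_\lambda&\cD y_{\lambda,i}\\0&1\end{pmatrix}, \]
where each entry acts by multiplication on $\Omega'[\epsilon]/(\epsilon^N)$. With $S=\ok[\epsilon]/(\epsilon^N)$, an element $\xi\in G$ acts by
\[ \xi(\cD\omega_K)=C_K(\xi)\cD\omega_K,\quad \xi(\cD\omega_\lambda)=C_\lambda(\xi)\cD\omega_\lambda,\quad \xi(\cD y_\lambda)=\cD y_\lambda+v_\lambda(\xi)\cD\omega_\lambda. \]
Here $C_K(\xi)\in S^\times$, $C_\lambda(\xi)\in\ok^\times C_K(\xi)^n$ and $v_\lambda(\xi)\in S^{s_\lambda}$. Let $G_1$ be the common kernel of all $C_K$ and $C_\lambda$. It contains the commutators of $G$. The $v_\lambda$ identify it with a closed subgroup of $\bigoplus S^{s_\lambda}$, on which conjugation by $\xi$ is multiplication by the $C_\lambda(\xi)$. It suffices to prove $G_1=\bigoplus S^{s_\lambda}$, because a polynomial relation then survives all translations.

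\emph{Separating the weights.} Let $\chi_\lambda=C_\lambda\bmod\epsilon$, and let $\mathbb T$ be a maximal torus of $G$. On $\mathbb T$ we have $C_\lambda=\chi_\lambda$. A character trivial on $\mathbb T$ has finite order on $G$. So if $\chi_\lambda^{p^i}=\chi_{\lambda'}^{p^j}$ on $\mathbb T$, then a power of $\omega_\lambda^{p^i}/\omega_{\lambda'}^{p^j}$ lies in $\cE_E$. Lemma \ref{lem:poles}(1) gives $K=K'$ and $np^i=n'p^j$. Hence $i=j$ and $n=n'$, and then $z=z'$. In the same way, $\chi_\lambda$ is nontrivial on $\mathbb T$.

Decompose an additive polynomial vanishing on $G_1$ under $\mathbb T$. Each piece vanishes on $G_1$ and is a $p^i$th power of a linear form on a single $S^{s_\lambda}$. Therefore $G_1=\bigoplus V_\lambda$ with $\ok$-subspaces $V_\lambda\subset S^{s_\lambda}$.

\emph{Reduction to order zero.} By Lemmas \ref{lem:sep} and \ref{lem:poles}(2), $\partial\omega_K/\omega_K$ is not $G$-invariant. So some $C_K(\xi)$ has a nonzero coefficient of $\epsilon$. As $p\nmid n$, the same holds for $C_\lambda(\xi)$, which therefore generates the $\ok$-algebra $S$. Thus $V_\lambda$ is an $S$-submodule.

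Suppose $V_\lambda\ne S^{s_\lambda}$. By Nakayama's lemma, a nonzero linear form $\ell$ on $\ok^{s_\lambda}$ kills $V_\lambda\bmod\epsilon$. The group $G$ acts on the affine line $\ell(y_\lambda)+\ok\omega_\lambda$ through the commutative quotient $G/G_1$. An element with $\chi_\lambda(\xi)\neq1$ has a unique fixed point $\ell(y_\lambda)+c\,\omega_\lambda$. This point is then fixed by $G$, so it lies in $\cE_E\perf$. If $z\ne1$, then $c=0$, since $\mathbf e_{c_\lambda}$ is transcendental over $\Omega_E$. In either case Lemma \ref{lem:sep} shows that a nonzero $F$-linear combination of the $y_{\lambda,i}$ is trivial. This is a contradiction.
\end{proof}

\subsection{Modules attached to representations}\label{sec:modules}
Fix a weight $(K,n,z)$. Let $\cW$ be the group of pairs $w=(\gamma,I)$, with $\gamma\in G_K$ and $I$ a fractional ideal, such that $\gamma=\sigma_I$ on $H^+\oF$. For each prime $P$ of $A$, it contains an inertia group $I_P$, through $\gamma\mapsto(\gamma,A)$, and an element $w_P=(\mathrm{Frob}_P,P)$. By Chebotarev's theorem it maps onto every finite Galois group $\Gal(E/K)$. The subgroup
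\[ \cW_\infty=\{(\gamma,bA)\in\cW:\ \gamma\in G_\infty,\ \sgn(b)=\chi(\gamma)^{-1}\} \]
maps onto the decomposition group at $\infty$. Every $b\in K^\times$ occurs in it, because $K_\infty(\pi_K)/K_\infty$ is totally ramified.

\begin{definition}
Let $\Lambda$ be a finite dimensional commutative $F$-algebra. A \emph{representation of weight $(K,n,z)$} is a homomorphism $r:\cW\to\GL_d(\Lambda)$ with two properties.
\begin{enumerate}
\item For large $E$, if $\gamma|_E=1$, then $r(\gamma,I)$ is the scalar $z^{\deg I}[I]^{-n}\in F$.
\item Either $\Lambda$ is a field, or $r$ is \emph{unramified}, that is, trivial on all $I_P$.
\end{enumerate}
Its \emph{defect} $\fd\subset\Lambda$ is the unit ideal if $z\ne1$. If $z=1$, it is the ideal generated by the entries of the matrices $r(\gamma,bA)-b^{-n}$, for $(\gamma,bA)\in\cW_\infty$ written as above. With $r$ acting on row vectors, we set
\[ L(r;T)=\prod_P\det\nolimits_\Lambda\bigl(1-T^{\deg P}r(w_P)\mid(\Lambda^d)^{I_P}\bigr)^{-1}. \]
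\end{definition}

Take $E$ large and Galois over $K$. Inside $\ok\otimes_F\widehat\cQ$ define
\[ \cL_0=\bigoplus_{i\bmod m}z^ie_i\fv^{-n}\ \subset\ \cL=\bigoplus_{i\bmod m}z^ie_i\cQ\ \subset\ \widehat\cL=\bigoplus_{i\bmod m}z^ie_i\widehat\cQ . \]
Extend $u_I$ to fractional ideals by $u_{bI}=(b\otimes1)u_I$ for $\sgn(b)=1$, and put
\[ \Phi(y)=zf^{-n}\phi(y),\qquad (\gamma,I)\cdot y=z^{\deg I}u_I^{-n}\gamma(y). \]
In our coordinate on $O_E\{\tau\}$, the maps $y\mapsto f\phi(y)$ and $y\mapsto u_I\gamma(y)$ are $\mu\mapsto\tau\mu$ and $\mu\mapsto\gamma(\mu)\rho_I$. So \eqref{eq:Hayes} shows that we have defined an action of $\cW$ on $\cL$, which preserves $\cL_0$ and commutes with $\Phi$. By \eqref{eq:div}, $\Phi(\cL_0)$ generates $\fj^{-n}\cL_0$. The congruence for $\rho_P$ gives
\begin{equation}\label{eq:Frob}
w_P=\Phi^{\deg P}\quad\text{on }\cL_0/\fP\cL_0,
\end{equation}
where $\fP$ is the prime of $O_E$ belonging to $\mathrm{Frob}_P$.

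The fixed space of $\Phi$ in $\widehat\cL$ is $F\omega^n$ if $z=1$, and zero otherwise. In particular $1-\Phi$ is injective on $\cL$. If $z=1$, then $(\gamma,bA)\in\cW_\infty$ multiplies $\omega^n$ by $b^{-n}$. This follows from Lemma \ref{lem:omega}(2) and $u_{bA}=b\otimes\sgn(b)^{-1}$.

Let $M$ be the module of rows $g\in(\Lambda\otimes_F\cL)^d$ with $w\cdot g=g\,r(w)$ for all $w\in\cW$. Put
\[ M_0=M\cap(\Lambda\otimes_F\cL_0)^d,\qquad M_1=\fj^{-n}M_0, \]
so that $\Phi(M_0)\subset M_1$. By property (1), the action $g\mapsto(w\cdot g)r(w)^{-1}$ factors through $\Gal(E/K)$. By Galois descent, $M$ does not depend on $E$ and spans $(\Lambda\otimes_F\cL)^d$ over $\cQ$.

The module $M_0$ is projective of rank $d$ over $\Lambda\otimes A$. If $\Lambda$ is a field, this holds because $\Lambda\otimes A$ is a Dedekind domain. If $r$ is unramified, then $M_0$ can be computed over the largest subextension of $E$ unramified outside $\infty$, and the claim follows by \'etale descent. In both cases $M_0$ is compatible with passing to quotients of $\Lambda$.

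Put $x=1\otimes t$ and $M_\infty=M_0\otimes_{\Lambda[x]}\Lambda((1/x))$. Descent identifies $M_\infty$ with the rows $g\in(\Lambda\otimes_F\widehat\cL)^d$ such that $w\cdot g=g\,r(w)$ for $w\in\cW_\infty$. Hence $M_\infty^\Phi=0$ for $z\neq1$, while for $z=1$
\begin{equation}\label{eq:horizontal}
M_\infty^\Phi=\{\omega^nv:\ v\in\Lambda^d,\ v\,r(\gamma,bA)=b^{-n}v\text{ for all }(\gamma,bA)\in\cW_\infty\}.
\end{equation}

\begin{lemma}\label{lem:split}
1) Let $y\in\widehat\cL$ with $\mu=y-\Phi y\in\cL$. Then the main component of $y$ is a logarithm. It is trivial if and only if $\mu\in(1-\Phi)\cL$ for large $E$.

2) Let $g\in M_\infty$ with $g-\Phi g\in M_1$. If all $F$-coordinates of its main component are trivial, then $g\in M_0+M_\infty^\Phi$.
\end{lemma}

\begin{proof}
1) The first claim holds because $y-\Phi^my\in\cL$. If $\mu\in(1-\Phi)\cL$, then $y\in\cL+F\omega^n$. Conversely, suppose that $e_0y$ is trivial. After subtracting a $\Phi$-fixed element we have $e_0y\in\cE_E$. The relation $y=\mu+\Phi y$ then shows, one component after another, that $y\in\cL$.

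2) By Part 1, $g-\Phi g=g'-\Phi g'$ with $g'\in(\Lambda\otimes_F\cL)^d$. Since $1-\Phi$ is injective on $\cL$, we have $g'\in M$. Let $D$ be the divisor of poles, relative to $\cL_0$, of an $F$-coordinate of $g'$. The same coordinate of $\Phi g'$ has divisor of poles $\phi^*D$ relative to $\fj^{-n}\cL_0$. Since $g'-\Phi g'\in M_1$, we get $\phi^*D\le D$. But $\deg\phi^*D=q\deg D$, so $D=0$ and $g'\in M_0$.
\end{proof}

\subsection{The trace formula}
Choose a basis $\mu_1,\dots,\mu_D$ of the free $\Lambda[x]$-module $M_0$. In column coordinates,
\[ \Phi g=B(x)g(x^q),\qquad B\in(x-t)^{-n}\Mat_D(\Lambda[x]). \]
The matrix of $\Phi^j$ is $B^{[j]}=B(x)B(x^q)\cdots B(x^{q^{j-1}})$. Let $\pp$ denote the principal part at $x=t$. It identifies $M_1/M_0$ with the free $\Lambda$-module $\fg=\pp(M_1)$. Since $x^{q^i}-t$ is a unit at $x=t$ for $i\geq1$, we have $\pp(\Phi^iM_1)\subset\fg$ for all $i$. A subscript $\mathbb C$ will denote $\otimes_F\Ci$.

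Fix $R\in|\Ci^\times|$ with $|t|<R<|t|^q$. Let $\cH$ be the Banach $\Lambda_{\mathbb C}$-module of series in $x^{-1}\Lambda_{\mathbb C}[[1/x]]^D$ that converge on $|x|\ge R$. It contains $\fg_{\mathbb C}$. For $g\in\cH$, the function $\Phi g$ is meromorphic on $|x|\ge R^{1/q}$, and $\pp(\Phi g)\in\fg_{\mathbb C}$. Let $\{\cdot\}$ delete the polynomial part of a series in $1/x$, and put
\[ \Theta g=\{\Phi g\}-\pp(\Phi g). \]
This operator on $\cH$ is compact, because $g(x)\mapsto g(x^q)$ is. For Fredholm determinants over Banach algebras, see \cite[\S A2]{Col}. The next result is a form of Dwork's trace formula; compare \cite{TW,And}.

\begin{proposition}\label{prop:trace}
We have $L(r;T)=\det(1-T\Theta)$. In particular $L(r;T)$ is entire, and $L(r):=L(r;1)\in\Lambda\otimes_FF_\infty$ is defined.
\end{proposition}

\begin{proof}
Let $\overline M_P$ be the module of rows in $(\Lambda\otimes_F\cL_0/\fP\cL_0)^d$ that are equivariant for the decomposition group of $\fP$. Inertia acts trivially on $\cL_0/\fP\cL_0$. So by descent and \eqref{eq:Frob}, $\det_\Lambda(1-T\Phi\mid\overline M_P)^{-1}$ is the Euler factor at $P$. Here we use that $\Phi$ permutes the $\deg P$ factors of $\Lambda\otimes A/P$ cyclically.

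If $r$ is unramified, then $M_0/PM_0=\overline M_P$. If $\Lambda$ is a field, then $\Phi$ is nilpotent on the kernel of $M_0/PM_0\to\overline M_P$. This map is onto: given $\bar g$, lift $\Phi^{-i}\bar g$ and apply $\Phi^i$; the results converge $\fP$-adically to an equivariant lift. In both cases $\Phi$ is zero on $P^iM_0/P^{i+1}M_0$ for $i\ge1$. Grouping the $P$ over the primes $\wp$ of $\F_q[x]$, we obtain
\begin{equation}\label{eq:Euler}
L(r;T)=\prod_\wp\det\bigl(1-T^{\deg\wp}B^{[\deg\wp]}(x_\wp)\bigr)^{-1},
\end{equation}
where $x_\wp$ is a root of $\wp$.

Write $B=\sum B_lx^l$ near $0$. For a Laurent polynomial $g\in\cH$, partial fractions show that $\Theta g$ is the principal part of $\Phi g$ at $0$. So $\Theta$ has the block matrix $(B_{qj-i})_{i,j\ge1}$. Suppose first that $B$ is a polynomial matrix with indeterminate coefficients over the Witt vectors of $\oF$, and use Teichm\"uller points. Summing over roots of unity gives
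\[ \sum_{c^{q^j}=c}\tr B^{[j]}(c)=(q^j-1)\tr\Theta^j+q^j\tr B_0^j . \]
So the product in \eqref{eq:Euler} equals $\det(1-T\Theta)\det(1-qT\Theta)^{-1}\det(1-qTB_0)^{-1}$. Reducing modulo $p$ proves the identity for all polynomial matrices over $\Lambda_{\mathbb C}$.

For our $B$ we have $\|B_l\|=O(|t|^{-l})$. Hence a principal minor of fixed size with indices $i_1,\dots,i_e$ is $O(|t|^{-(q-1)(i_1+\dots+i_e)})$, uniformly over all truncations of $B$. We may therefore pass to the limit in each coefficient of $T$.
\end{proof}

The Euler product need not converge at $T=1$. The next lemma makes up for this by changing the absolute value. Call a $\Ci$-linear form on $\cH$ \emph{finite} if it is an $F$-linear combination of finitely many $F$-coordinates of Taylor coefficients at $\infty$ and at the points $t^{q^i}$, $i\ge1$.

\begin{lemma}\label{lem:finite}
A finite linear form $\ell$ with $\ell\circ\Theta=\ell$ is zero.
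\end{lemma}

\begin{proof}
Regard $B$ as a matrix over $F(x)$. As $v$ runs through an $F$-basis of $\Lambda^D$, the series $\sum_{i\ge1}\ell(x^{-i}v)x^{i-1}$ form a row $\eta$. Its entries lie in $F(x)$ because $\ell$ is finite. Put $\mathcal C(\sum c_ix^i)=\sum c_{qi+q-1}x^i$. The hypothesis says $\eta=\mathcal C(\eta B)$, so $\eta=\mathcal C^j(\eta B^{[j]})$ for all $j$. The decomposition $F(x)=\bigoplus_{i<q}x^iF(x^q)$ is orthogonal for the Gauss norm of any absolute value $|\cdot|'$ on $\ok$, so $\mathcal C$ does not increase this norm. It is therefore enough to find $|\cdot|'$ for which $B^{[jm]}\to0$.

On series in $\Omega_E$ with bounded coefficients, the supremum $\|\cdot\|$ of the coefficients is multiplicative and $\varphi$-invariant. It extends to an absolute value on $\cE_E$. This restricts to the Gauss norm on $F(x)$, and a basis of $E/\F_Q(t)$ is an orthonormal basis of $\cE_E/F(x)$.

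If $|\cdot|'$ is bounded on $A$, then $\omega_K$ is bounded, so $\|a_K\|=1$. If it is unbounded on $A$, then $\|a_K\|>1$. Indeed, expanding $\rho_b$ gives $|b|'\le\sup_i\|e_0f_i\|$ for all $b\in A$, while $\|e_0f_{i+m}\|=\|a_K\|\,\|e_0f_i\|$.

If $z=1$, take the absolute value of $\Ci$. Otherwise $z\notin\oF$, and we take one with $|z|'<1$. In both cases $\Phi^m=z^ma_K^{-n}\varphi$ multiplies norms on $\cE_E$ by a constant less than $1$. Taking main components embeds $M$ $F(x)$-linearly in $(\Lambda\otimes_F\cE_E)^d$. Hence $B^{[jm]}\to0$.
\end{proof}

\subsection{A determinant formula}\label{sec:det}
For $g=\sum g_i(x)\mu_i\in M_0+\cH$, put $\ev(g)=\sum g_i(t^\kappa)\ev(e_0\mu_i)\in\Lambda_{\mathbb C}^d$. If also $g\in M_\infty$, this is the value of its main component.

\begin{lemma}\label{lem:beta}
There is a free direct summand $\fb\subset\fg$ of rank $d$ with the following property. For each large power $\kappa=q^j$ of $Q$ there is an isomorphism $\beta:\Lambda^d\to\fb$ such that $\pp(\Phi^jg)=\beta(\ev g)$ for all $g\in M_0+\cH$.
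\end{lemma}

\begin{proof}
Let $\fj_\kappa$ be generated by the elements $b^\kappa\otimes1-1\otimes b$, $b\in A$. Then $\phi^j(\fj_\kappa)\subset\fj^\kappa$. So for $\kappa\ge n$, the map $\pp\circ\Phi^j$ on $M_0$ factors through $M_0/\fj_\kappa M_0$, which is free of rank $d$ over $\Lambda$. Since $M_0$ spans $(\Lambda\otimes_F\cL)^d$, the map $\ev$ identifies this quotient with $\Lambda^d$ for large $\kappa$. This defines $\beta:\Lambda^d\to\fg$. The formula extends to $\cH$, because $g_i(x^\kappa)\equiv g_i(t^\kappa)\bmod(x-t)^\kappa$.

Locally at $\fj$, the set $\Phi^jM_0$ generates $M_1$, since the same holds for $\cL_0$ and $F\otimes O_E$ is \'etale over $F\otimes A$ there. So the composite $\Lambda^d\to\fg\to M_1/\fj M_1$ is onto, hence bijective, and $\beta$ is split injective. Finally, $\Phi^{j+1}M_0\subset(x^{q^j}-t)^{-n}\Phi^jM_0$, and $x^{q^j}-t$ is a nonzero constant modulo $(x-t)^n$. So the images of the maps $\beta$ decrease with $j$. Having equal length, they coincide.
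\end{proof}

\begin{proposition}\label{prop:det}
There is a $\Lambda$-module $U$ with $M_0+M_\infty^\Phi\subset U\subset M_\infty$ and $(1-\Phi)U\subset M_1$, such that $U/M_0$ is free of rank $d$ and compatible with quotients of $\Lambda$. For each large $\kappa$ there is a $\Lambda$-linear map $\reg:U/M_0\to(\Lambda\otimes_FF_\infty)^d$ such that:

1) $\reg(g)-\ev(g)\in\Lambda^d$ for $g\in U$, and $\reg(g)=\ev(g)$ for $g\in M_\infty^\Phi$;

2) $L(r)\in\Lambda^\times\det(\reg g_1,\dots,\reg g_d)$ for every basis $g_1,\dots,g_d$ of $U/M_0$.
\end{proposition}

\begin{proof}
On $\cH\oplus\fg_{\mathbb C}$ consider the operator
\[ \cT(g,s)=\bigl(g-\{\Phi g\}-s,\ s+\pp(\Phi g)\bigr). \]
Adding the second component to the first gives $g-\Theta g$. So $\det\cT=L(r)$ by Proposition \ref{prop:trace}.

Write $\cH=\cH'\oplus\cH''$, where $\cH''$ consists of the series of order greater than $N_0$ in $1/x$, and $\cH'$ of the truncations. For large $N_0$, the operator $\Phi$ preserves $\cH''$, raises orders there, and has norm less than $1$. Then $1-\Phi$ is invertible on $\cH''$ with determinant $1$. Given $(g',s)\in\cH'\oplus\fg_{\mathbb C}$, there is a unique $g\in g'+\cH''$ such that $\cT(g,s)\in\cH'\oplus\fg_{\mathbb C}$. Call this value $\cT'(g',s)$. The map $\cT'$ is a Schur complement of $\cT$, so $\det\cT'=L(r)$.

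Suppose that $(g',s)$ has coefficients in $\Lambda$. By recursion so has $g$, and so has the first component $h$ of $\cT'(g',s)$. The element $\mu=g-\Phi g$ lies in $h+s+M_0$. By Lemma \ref{lem:beta}, the second component is
\begin{equation}\label{eq:log}
\log(g):=\pp(\mu)+\pp(\Phi g)=\sum_{i=0}^{j-1}\pp(\Phi^i\mu)+\beta(\ev g),
\end{equation}
and the finite sum lies in $\fg$. Hence the induced map $\overline{\cT'}:\cH'\oplus\fg_{\mathbb C}\to\cH'\oplus(\fg/\fb)_{\mathbb C}$ is defined over $\Lambda$.

We claim that $\overline{\cT'}$ is onto. Let $(\ell_1,\ell_2)$ be a linear form on $\cH'\oplus\fg_{\mathbb C}$, defined over $F$, that kills $\fb$ and the image of $\cT'$. Extend $\ell_1$ to $\cH$ by
\[ \ell_1(g'')=-\sum_{i=1}^{j-1}\ell_2(\pp\Phi^ig''),\qquad g''\in\cH''. \]
This is a finite form. The value of $(\ell_1,\ell_2)$ on $\cT(g'',0)$ is $\ell_2(\pp\Phi^jg'')=0$. So $(\ell_1,\ell_2)$ kills the whole image of $\cT$. Taking $s=-\pp(\Phi g)$ gives $\ell_1=\ell_1\circ\Theta$, so $\ell_1=0$ by Lemma \ref{lem:finite}. Taking $g=0$ gives $\ell_2=0$. This proves the claim.

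Thus the kernel of $\overline{\cT'}$ over $\Lambda$ is free of rank $d$ and compatible with quotients of $\Lambda$. Up to $\Lambda^\times$, $\det\cT'$ is the determinant of the map from this kernel to $\fb_{\mathbb C}$. Every $g\in M_\infty$ with $g-\Phi g\in M_1$ lies in $M_0+\cH$, since its tail is given by the same recursion as above. So the kernel is $U/M_0$, where
\[ U=\{g\in M_\infty:\ g-\Phi g\in M_1,\ \log(g)\in\fb_{\mathbb C}\}. \]
Put $\reg=\beta^{-1}\circ\log$. This gives Part 2. The inclusion $M_\infty^\Phi\subset U$ and Part 1 follow from \eqref{eq:log}.
\end{proof}

\subsection{Differential independence of $L$-values}\label{sec:main}
A finite family of representations $r_i:\cW\to\GL_{d_i}(\Lambda_i)$ of one weight is \emph{full} if the map $F[\cW]\to\prod_i\Mat_{d_i}(\Lambda_i)$ is onto.

\begin{theorem}\label{thm:main}
1) For every representation $r$, the image of $L(r)$ modulo the defect $\fd$ lies in $(\Lambda/\fd)^\times\pi_K^{nd}$.

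2) Take finitely many weights with $p\nmid n$ and a full family for each. For each member $r$, choose $F$-linear forms $\ell:\Lambda\to F$ whose restrictions to the defect are linearly independent. Then all the numbers $\ell(L(r))\in F_\infty$ together are differentially independent over $\cP$.
\end{theorem}

\begin{proof}
1) We may assume $\fd=0$ and $\Lambda\ne0$. By \eqref{eq:horizontal}, $v\mapsto\omega^nv$ maps $\Lambda^d$ to $U/M_0$, and $\reg(\omega^nv)=\ev(\omega_K)^nv$. So this map is injective, hence bijective by length. Apply Proposition \ref{prop:det} and Lemma \ref{lem:omega}(3).

2) Fix $N$ and $\mathcal K$ as in Theorem \ref{thm:logs}. It suffices to treat hyperderivatives of order less than $N$ over $\cP_N$.

\emph{Step 1: a right ideal.} Fix a weight and put $\cA=\prod\Mat_{d_i}(\Lambda_i)$. For each member of the family, take representatives $g_1,\dots,g_d\in U$ of a basis of $U/M_0$ as the rows of a matrix. These matrices form an element $Y\in\cA\otimes_F\widehat\cL$. The element $\mu=Y-\Phi Y$ lies in $\cA\otimes_F\cL$ and satisfies $w\cdot\mu=\mu\,r(w)$, where $r=(r_i)$.

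Let $\fr\subset\cA$ be the common kernel of the $F$-linear forms $\psi$ for which $\psi(e_0Y)$ is a trivial logarithm. By Lemma \ref{lem:split}(1), these are the $\psi$ with $\psi(\mu)\in(1-\Phi)\cL$, for large $E$. Since $\psi(\mu\,r(w))=w\cdot\psi(\mu)$, the space $\fr$ is stable under right multiplication by $r(\cW)$. By fullness it is a right ideal. So $\fr=\prod\fr_i$ with right ideals $\fr_i\subset\Mat_{d_i}(\Lambda_i)$.

Choose an $F$-basis $(C_a)$ of $\fr$ adapted to this product, and complete it to a basis of $\cA$. The coordinates $y_a$ of $e_0Y$ along the $C_a$ are independent modulo trivial logarithms, and the other coordinates are trivial. Choose one large $\kappa$ for all weights and put $x_a=\ev(y_a)$. By Theorem \ref{thm:logs}, the numbers $\partial^lx_a$, for $l<N$ and all weights together, are algebraically independent over $\cP_N$. By Proposition \ref{prop:det}, for each member $r_i$ we have
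\begin{equation}\label{eq:poly}
L(r_i)=c_i\det R_i,\qquad R_i=R_i^0+\sum_{C_a\in\fr_i}x_aC_a .
\end{equation}
Here $c_i\in\Lambda_i^\times$, the rows of $R_i$ are the $\reg g_j$, and $R_i^0$ has entries in $\Lambda_i+\Lambda_i\pi_K^n$.

\emph{Step 2: $L(r_i)$ is a unit.} The reduction of $r_i$ modulo a maximal ideal is a full family with one member. So we may assume that there is a single $r$ and that $\Lambda$ is a field. Then $\Lambda\otimes_FF_\infty$ is a field too. After changing the basis $(g_j)$, the right ideal $\fr$ consists of all matrices whose rows after the $s$th vanish, for some $s$.

By Lemma \ref{lem:split}(2), for $j>s$ we may take $g_j=\omega^nv_j$, and these $v_j\in\Lambda^d$ are linearly independent. So the last $d-s$ rows of $R$ are the independent rows $\ev(\omega_K)^nv_j$. The $F$-coordinates of the first $s$ rows are algebraically independent over $F(\pi_K)$. Hence $\det R\ne0$.

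\emph{Step 3: the entries of $\fr_i$.} Let $\fe\subset\Lambda_i$ be the ideal generated by the entries of the matrices in $\fr_i$. Since $\fr_i$ is a right ideal, $\fe=\tr(\fr_i)$. We claim that $\fe$ contains the defect of $r_i$. We may assume $\fe\ne\Lambda_i$. Modulo $\fe$, all coordinates of the $g_j$ are trivial. By Lemma \ref{lem:split}(2), over $\Lambda_i/\fe$ the free module $U/M_0$ has a basis of $\Phi$-fixed elements. So $z=1$, and this basis has the form $\omega^nv_1,\dots,\omega^nv_d$. The $v_j$ are independent, so by length they form a basis of $(\Lambda_i/\fe)^d$. Now \eqref{eq:horizontal} proves the claim.

\emph{Step 4: the Jacobian.} Regard \eqref{eq:poly} as a polynomial in the $x_a$. Its differential is $C\mapsto L(r_i)\tr(CR_i^{-1})$ on $\fr_i\otimes_FF_\infty$. By Step 2, and because $\fr_i$ is a right ideal, the image is $\fe\otimes_FF_\infty$. By Step 3, the Jacobian matrix $J$ of all the $\ell(L(r))$ with respect to all the $x_a$ has independent rows.

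By Leibniz's rule, $\partial^l\ell(L(r))$ is a polynomial over $\cP_N$ in the $\partial^{l'}x_a$ with $l'\le l$. Its partial derivatives with respect to the $\partial^lx_a$ are the entries of $J$. So the Jacobian matrix of these polynomials, for $l<N$, is block triangular with diagonal blocks $J$, and its rows are independent. In any characteristic, polynomials with independent differentials are algebraically independent. This completes the proof.
\end{proof}

\section{Differential relations among Anderson's zeta values}\label{sec:partial}

Let $h\in F[X]$ with $h(0)\ne0$. The function $\zeta(\fa,\nu,n;X)$ has a remainder in $F_\infty[X]/(h)$, which records its Taylor coefficients at the roots of $h$.

\begin{theorem}\label{thm:remainder}
Let $(K,\fa,\nu,n)$ vary as in Theorem \ref{thm:A}. For each, choose linearly independent $F$-linear forms on $F[X]/(h)$. When $\nu=0$, require them to stay independent on the ideal $(X-1)$. Then the values of these forms on the remainders of the $\zeta(\fa,\nu,n;X)$ are differentially independent over $\cP$.
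\end{theorem}

\begin{proof}
Fix $K$ and $n$. Take the group algebra of the group of fractional ideals over $F[X]/(h)$, with basis $\langle I\rangle$. Let $\Lambda_\nu$ be its quotient by the relations
\[ \langle bA\rangle=\sgn(b)^\nu\,b^{-n}X^{-v_\infty(b)},\qquad b\in K^\times. \]
These are consistent because $\nu\equiv n\pmod{q-1}$. So $\Lambda_\nu$ is free over $F[X]/(h)$ on the elements $\langle\fa^{-1}\rangle$. Put $\Lambda=\prod_\nu\Lambda_\nu$ and $r(\gamma,I)=\langle I\rangle$. The $F$-span of $r(\cW)$ contains $X$ and all elements $(\sgn(b)^\nu)_\nu$, so it is all of $\Lambda$.

Each irreducible factor of $h$ has a single root. So $\Lambda$ is a product of factors indexed by $z\in\mathcal Z$, the factor for $z$ collecting the roots in $\oF^\times z^{d_\infty}$. On that factor, $X^e=z^{ed_\infty}$ for sufficiently divisible $e$. Hence $r$ is there a full unramified representation of weight $(K,n,z)$.

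Every $b\in K^\times$ occurs in $\cW_\infty$. So the product of the defects is generated by the elements $\sgn(b)^\nu X^{-v_\infty(b)}-1$. It is $(X-1)$ in $\Lambda_0$ and the unit ideal in the other $\Lambda_\nu$.

Finally, each nonzero integral ideal is $b\fa^{-1}$ for one $\fa$ and for $q-1$ elements $b\in\fa$. Therefore the $\nu$-component of $L(r)$ is
\[ \sum_{I\subset A}\langle I\rangle=-\sum_\fa\zeta(\fa,\nu,n;X)\,\langle\fa^{-1}\rangle, \]
the left side being summed by degree. Apply Theorem \ref{thm:main}(2) to any finite set of pairs $(K,n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Given finitely many of the numbers, choose $h$ vanishing to sufficient order at the points $z$ involved. The Taylor coefficients at the roots of $h$, up to their multiplicities, form a basis of linear forms on $\ok[X]/(h)$. Those other than the value at $1$ restrict to a basis of linear forms on $(X-1)$.

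If all the $z$ lie in $F$, we may take $h$ split over $F$. These forms are then defined over $F$, and Theorem \ref{thm:remainder} applies directly. In general, the Taylor coefficients in question differ from a family covered by Theorem \ref{thm:remainder} by an invertible $\ok$-linear substitution and by elements of $\ok\pi_K^n$. This preserves algebraic independence over $\cP$.
\end{proof}

Suppose that $d_\infty=1$. Then $H^+$ is the Hilbert class field $H$. Let $\psi(I)$ be the constant term of $\rho_I$. Anderson's zeta values are $\zeta_\rho(b,n)=\sum_{I\subset A}\sigma_I(b)\psi(I)^{-n}$ for $b\in H$.

\begin{corollary}
Let $K$ have any genus, with $d_\infty=1$, and let $(b_i)$ be a $K$-basis of $H$. Then $\pi_K$ and the values $\zeta_\rho(b_i,n)$ with $p\nmid n$ and $(q-1)\nmid n$ are differentially independent over $F$.
\end{corollary}

\begin{proof}
Extend $\psi$ to fractional ideals, so that $\psi(bI)=b\,\psi(I)$ for $\sgn(b)=1$. Then
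\[ \zeta_\rho(b_i,n)=-\sum_\fa\sigma_\fa^{-1}(b_i)\,\psi(\fa^{-1})^{-n}\,\zeta(\fa,n,n;1). \]
The matrix of this substitution is invertible over $H\subset F$. Now use Theorems \ref{thm:A} and \ref{thm:C}(2).
\end{proof}

\section{Differential relations among Goss's zeta values}\label{sec:Goss}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix a weight $(K,n,z)$. Let $\varrho:G_K\to\GL_d(\oF)$ be the matrix form of an irreducible $V$, and put
\[ r(\gamma,I)=z^{\deg I}[I]^{-n}\varrho(\gamma)\in\GL_d(\ok). \]
The $F$-span $\cA_V$ of $r(\cW)$ is a finite dimensional algebra. By Burnside's theorem it spans $\Mat_d(\ok)$ over $\ok$. So it has no nonzero nilpotent ideal, and its centre is a subfield $\Lambda=F(\theta^{1/p^e})$ of $\ok$. Thus $\cA_V$ is central simple over the separably closed field $\Lambda$. After conjugation, $\cA_V=\Mat_d(\Lambda)$. Then $r$ is a representation of weight $(K,n,z)$ over $\Lambda$. Since invariant rows are dual to coinvariant columns, $L(r)=L(V,n;z)$.

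Suppose that $V$ and $V'$ give the same kernel in $F[\cW]$. The resulting $F$-isomorphism $\cA_V\to\cA_{V'}$ is the identity on the centres, which are purely inseparable over $F$. So it extends to a $\ok$-automorphism of $\Mat_d(\ok)$. This is inner, so $V\simeq V'$. By the Chinese remainder theorem, finitely many nonisomorphic $V$ therefore give a full family.

For $z=1$ and $(\gamma,bA)\in\cW_\infty$ we have $r(\gamma,bA)=b^{-n}\chi(\gamma)^{-n}\varrho(\gamma)$. So the defect is $0$ in the critical case and $\Lambda$ otherwise. The critical case follows from Theorem \ref{thm:main}(1).

In the other case write $L(r)=\sum_{i<p^e}\theta^{i/p^e}x_i$ with $x_i\in F_\infty$. By Theorem \ref{thm:main}(2), all the $x_i$, for all $(K,V,n,z)$ together, are differentially independent over $\cP$. In particular they are nonzero, so $L(r)^\sharp=\sum_i\theta^ix_i^{p^e}$. Applying $\cD$ gives, for $0\le l<p^e$ and $j\ge0$,
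\[ \partial^{jp^e+l}\bigl(L(r)^\sharp\bigr)=\sum_{l\le i<p^e}\binom il\theta^{i-l}(\partial^jx_i)^{p^e}. \]
For each $j$ this substitution is unitriangular, and the theorem follows.
\end{proof}

For a finite extension $L/K$, Goss's zeta value is $\zeta_{O_L}(n)=\sum_J[N_{L/K}J]^{-n}$, where $J$ runs through the nonzero ideals of the integral closure $O_L$ of $A$.

\begin{corollary}
Let $K$ be a base field, and let $n$ run through the positive integers divisible neither by $p$ nor by $q^{d_\infty}-1$.

1) The numbers $\pi_K$ and $\zeta_A(n)^\sharp$ are differentially independent over $F$.

2) For every finite extension $L/K$, the numbers $\pi_K$ and $\zeta_{O_L}(n)$ are algebraically independent over $\ok$.
\end{corollary}

\begin{proof}
The character $\chi$ has order $q^{d_\infty}-1$, so the trivial representation is not critical at these $n$. Part 1 follows from Theorems \ref{thm:B} and \ref{thm:C}(2).

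For Part 2, let $V$ run through the composition factors of the permutation representation on the $K$-embeddings of $L$ in $\ok$. Then $\zeta_{O_L}(n)$ and $\prod_VL(V,n;1)$ have the same Euler factors at almost all primes, so they agree up to $\ok^\times$. Thus $\zeta_{O_L}(n)$ is a monomial in $\pi_K$ and the noncritical values with exponent $n$. The value $\zeta_A(n)$ occurs in it, because the trivial representation is a composition factor. These monomials and $\pi_K$ are multiplicatively independent monomials in algebraically independent numbers. Hence they are algebraically independent.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} G. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory 80 (2000).
\bibitem{AT} G. Anderson, D. Thakur, \emph{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. 132 (1990).
\bibitem{ANT} B. Angl\`es, T. Ngo Dac, F. Tavares Ribeiro, \emph{On special $L$-values of $t$-modules}, Adv. Math. 372 (2020).
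\bibitem{BCPW} W. D. Brownawell, C.-Y. Chang, M. Papanikolas, F.-T. Wei, \emph{Function field analogue of Shimura's conjecture on period symbols}, arXiv:2203.09131.
\bibitem{CGL} X. Caruso, Q. Gazda, A. Lucas, \emph{Class formulas for effective Anderson motives}, arXiv:2609.17321.
\bibitem{CPY} C.-Y. Chang, M. Papanikolas, J. Yu, \emph{Frobenius difference equations and algebraic independence of zeta values in positive equal characteristic}, arXiv:0804.0038.
\bibitem{CY} C.-Y. Chang, J. Yu, \emph{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. 216 (2007).
\bibitem{Col} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).
\bibitem{Den} L. Denis, \emph{Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$}, Bull. Austral. Math. Soc. 74 (2006).
\bibitem{Est} G. Estienne, \emph{Mahler's method and Carlitz logarithms}, arXiv:2603.18832.
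\bibitem{Fer} G. Fernandes, \emph{M\'ethode de Mahler en caract\'eristique non nulle : un analogue du th\'eor\`eme de Ku. Nishioka}, Ann. Inst. Fourier 68 (2018), arXiv:1707.08033.
\bibitem{GM} Q. Gazda, A. Maurischat, \emph{Carlitz twists: their motivic cohomology, regulators, zeta values and polylogarithms}, arXiv:2212.02972.
\bibitem{GeN} O. Gezmi\c s, C. Namoijam, \emph{On the transcendence of special values of Goss $L$-functions attached to Drinfeld modules}, arXiv:2110.02569.
\bibitem{Gos} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.
\bibitem{GND} N. Green, T. Ngo Dac, \emph{Algebraic relations among Goss's zeta values on elliptic curves}, arXiv:2004.08461.
\bibitem{HM} R. Harada, D. Matsuzuki, \emph{Hyperderivatives of the deformation series associated with arithmetic gamma values and characteristic $p$ multiple zeta values}, arXiv:2408.10730.
\bibitem{Har} C. Hardouin, \emph{Unipotent radicals of Tannakian Galois groups in positive characteristic}, S\'emin. Congr. 23, Soc. Math. France, 2011.
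\bibitem{Hay} D. Hayes, \emph{A brief introduction to Drinfeld modules}, in: The arithmetic of function fields, de Gruyter, 1992.
\bibitem{Laf} V. Lafforgue, \emph{Valeurs sp\'eciales des fonctions $L$ en caract\'eristique $p$}, J. Number Theory 129 (2009).
\bibitem{LP} B. Lutes, M. Papanikolas, \emph{Algebraic independence of values of Goss $L$-functions at $s=1$}, arXiv:1105.6341.
\bibitem{Mau1} A. Maurischat, \emph{Prolongations of $t$-motives and algebraic independence of periods}, arXiv:1710.08252.
\bibitem{Mau2} A. Maurischat, \emph{Algebraic independence of the Carlitz period and its hyperderivatives}, arXiv:2104.02630.
\bibitem{MN} A. Maurischat, C. Namoijam, \emph{Algebraic independence of periods of Anderson modules and their hyperderivatives}, arXiv:2609.24699.
\bibitem{Nam} C. Namoijam, \emph{Algebraic relations among hyperderivatives of periods and logarithms of Drinfeld modules}, arXiv:2103.09485.
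\bibitem{NP} C. Namoijam, M. Papanikolas, \emph{Hyperderivatives of periods and quasi-periods for Anderson $t$-modules}, arXiv:2103.05836.
\bibitem{PS} M. van der Put, M. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem{Tae} L. Taelman, \emph{Special $L$-values of Drinfeld modules}, Ann. of Math. 175 (2012).
\bibitem{TW} Y. Taguchi, D. Wan, \emph{$L$-functions of $\varphi$-sheaves and Drinfeld modules}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Ye} J. Ye, \emph{On the transcendence of twisted special $L$-values at non-negative integers in characteristic $p$}, arXiv:2607.26416.
\end{thebibliography}

\end{document}
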